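\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Logarithmic Ehrhard Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ehrhard's inequality upgrades Gaussian log-concavity to an inequality that
is exact for parallel halfspaces. We prove a corresponding upgrade of the
logarithmic Brunn-Minkowski inequality for symmetric convex sets. On the
sphere, and for every Student measure with at most two degrees of freedom,
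our inequality is sharp in all dimensions and for all values of the
measure, with equality for parallel slabs. For the Gaussian measure, we
determine the optimal concavity up to a universal factor.
\end{abstract}

\maketitle

\section{Introduction}

The Brunn-Minkowski inequality implies that the standard Gaussian measure
$\gamma_n$ on $\R^n$ is log-concave. This fact has two deep refinements,
which point in different directions and have been proved by unrelated
methods. Our purpose is to bring them together.

The first refinement improves the function that is applied to the measure.
Let $\Phi$ be the Gaussian distribution function. The inequality of Ehrhard
and Borell \cite{Ehr83,Bor03} reads
$$
	(1-\lambda)\,\Phi^{-1}(\gamma_n(K))+\lambda\,\Phi^{-1}(\gamma_n(L))
	\le \Phi^{-1}(\gamma_n((1-\lambda)K+\lambda L)).
$$
Each set is measured here by the position of the halfspace of equal
measure, so parallel halfspaces give equality at every scale.

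The second refinement improves the way in which sets are added. By a
\emph{symmetric convex set} we always mean a closed convex set $K=-K$ with
nonempty interior; its support function $h_K$ takes values in $(0,\infty]$
on the unit sphere. For $0<\lambda<1$, the logarithmic combination
$$
	[K,L]_\lambda:=\{x:|\langle x,\theta\rangle|\le
	h_K(\theta)^{1-\lambda}h_L(\theta)^\lambda
	\mbox{ for all }\theta\in S^{n-1}\}
$$
is contained in the closure of $(1-\lambda)K+\lambda L$, and can be much
smaller. B\"or\"oczky, Lutwak, Yang, and Zhang \cite{BLYZ12} conjectured
that volume is nonetheless log-concave under this operation. This was
recently proved in \cite{OAI26}, and it extends to all even log-concave
measures by a theorem of Saroglou \cite{Sar16}. In particular,
\begin{equation}
\label{eq:logbm}
	(1-\lambda)\log\gamma_n(K)+\lambda\log\gamma_n(L)
	\le\log\gamma_n([K,L]_\lambda).
\end{equation}
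For dilates $K,L$, this is the B-inequality of Cordero-Erausquelin,
Fradelizi, and Maurey \cite{CFM04}.

Van Handel \cite{vH18} raises the problem of finding Ehrhard-type forms of
other results of Brunn-Minkowski theory, and treats Barthe's inequality by
means of a stochastic game. The problem is especially stubborn for
inequalities that require symmetry. Both the game and Borell's heat flow
work by translating the sets, and a translation destroys the hypothesis.
For Minkowski sums of symmetric sets, a dimensional improvement of
log-concavity is known \cite{EM21}, and a sharp form has been conjectured
by Livshyts \cite{Liv24}. We consider the following question: \emph{what is
the best function that can replace the logarithm in the logarithmic
Brunn-Minkowski inequality?}

\subsection{The sharp inequality}

Slabs $\{|x_1|\le w\}$ impose an obvious limit, as logarithmic combination
of parallel slabs interpolates $\log w$ linearly. The most one can hope
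for is therefore that \emph{the width of the slab of equal measure is
log-concave}. Our main result establishes this for the Student measures
$$
	\pi_k(dx)=c_{n,k}\,(1+\|x\|^2)^{-(n+k)/2}\,dx,\qquad 0<k\le2 .
$$

The case $k=1$ is the central projection of the uniform probability measure
$\sigma$ on $S^n$, and has a purely geometric formulation. Fix a pole
$o\in S^n$. For a unit vector $\theta\perp o$, the lune
$\{\xi\in S^n:|\langle\xi,\theta\rangle|\le\langle\xi,o\rangle\tan r\}$ has
half-angle $r$ and measure $r/\pi$. If $A\subset S^n$ is convex and
symmetric about $o$, let $r_A(\theta)$ be the half-angle of the smallest
such lune that contains $A$.

\begin{mthm}[spherical case]
Let $A,B\subset S^n$ be intersections of lunes centered at $o$, with
nonempty interior. Let $C$ be the intersection of the lunes with
$\tan r=(\tan r_A(\theta))^{1-\lambda}(\tan r_B(\theta))^\lambda$. Then
$$
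	\tan(\pi\sigma(A))^{1-\lambda}\,\tan(\pi\sigma(B))^{\lambda}
	\le\tan(\pi\sigma(C)).
$$
\end{mthm}

Equality holds for any two lunes with the same direction $\theta$, while
shrinking the sets to the pole returns the logarithmic Brunn-Minkowski
inequality for volume. The general statement is Theorem \ref{thm:main}
below. Ehrhard-type inequalities for Cauchy and other radial measures were
recently obtained in \cite{HTW26,BMZ26}; these concern Minkowski sums.

\subsection{The Gaussian measure}

After rescaling, $\pi_k$ tends to $\gamma_n$ as $k\to\infty$. At this
endpoint we fall short of the exact inequality. We prove in section
\ref{sec:gauss} that \eqref{eq:logbm} admits a dimension-free improvement
whose strength matches that of slabs, at every value of the measure, up to
a universal factor. Whether the factor can be removed remains open.

\subsection{The moment map method}

We build on the proof in \cite{OAI26}, which derives \eqref{eq:logbm} from
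a variance inequality by a computation in moment coordinates. The test
functions of section \ref{sec:var}, their density, and the part of the
computation that yields \eqref{eq:logbm} are due to \cite{OAI26}.

That computation leaves a nonnegative remainder, and our results come from
putting it to use. One part of the remainder is large enough to incorporate
the even Poincar\'e inequality of \cite{CFM04}, with its optimal constant
$\frac12$, at no cost. We apply the resulting inequality in one extra
dimension, to a test function that vanishes on the boundary of the cone
over the set and is quadratic when the set is a slab. (Test functions that
vanish on the boundary also appear in \cite{Liv24}.) This reduces the sharp
inequality to a statement about the distribution of a Gaussian norm, which
we deduce from the S-inequality of Lata{\l}a and Oleszkiewicz \cite{LO99}.
The other part of the remainder yields the Gaussian result.

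\section{Two variance inequalities}
\label{sec:var}

\subsection{Setting and statement}

Fix $n\ge2$, an even integer $q\ge2$, and nonzero vectors
$p_1,\ldots,p_m\in\R^n$. Define
$$
	U_i(x):=\langle p_i,x\rangle^q,\qquad U:=\sum_iU_i,\qquad
	V(x):=\tfrac12\|x\|^2+U(x),
$$
and let $\mu$ be the probability measure with density proportional to
$e^{-V}$. Expectations in this section refer to $\mu$. We write
$\partial_j^*=\partial_jV-\partial_j$ for the adjoint of $\partial_j$ in
$L^2(\mu)$, and sum over repeated coordinate indices.

We require two facts from \cite[\S\S3--5]{OAI26}. The first is a smooth
form of the moment measure theorem \cite{CK15}; the matrix $\tau$ is
Fathi's Stein kernel \cite{Fat19}.

\begin{lem}[\cite{OAI26}]
\label{lem:moment}
There is a smooth even function $\varphi$ with $0<\nabla^2\varphi\le4I$
such that $\nu(dz)=e^{-\varphi(z)}dz$ is a probability measure, and
$z\mapsto x=\nabla\varphi(z)$ is a diffeomorphism of $\R^n$ that maps $\nu$
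to $\mu$. Set $\tau(x):=\nabla^2\varphi(z)$. Then the functions
\begin{equation}
\label{eq:tests}
	f=\partial_i^*\partial_j^*(\tau\,\nabla^2u\,\tau)_{ij},\qquad
	u\in C_c^\infty(\R^n)\mbox{ even},
\end{equation}
are dense among the even functions of mean zero in $L^2(\mu)$.
\end{lem}

The bound on $\tau$ improves itself. By Caffarelli's contraction theorem
\cite{Caf00,CP23}, if $\nabla^2\varphi\le\Lambda I$ and $\nabla^2V\ge I$,
the Brenier map from $\nu$ to $\mu$ is $\sqrt\Lambda$-Lipschitz. As this
map is $\nabla\varphi$, the best $\Lambda$ satisfies
$\Lambda\le\sqrt\Lambda$. Thus
\begin{equation}
\label{eq:tau}
	0<\tau\le I.
\end{equation}
We regard $z$ as a function of $x$, and define
$$
	\Xi:=\E\|I-\tau\|_{\rm HS}^2+\tfrac12\E\|z-x\|^2 .
$$

\begin{thm}
\label{thm:var}
Let $c_1,\ldots,c_m,\beta\in\R$, and let $\psi\in L^2(\mu)$ be even and
locally Lipschitz. Then
\begin{align}
\label{eq:var1}
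	\Var\Big(\sum_ic_iU_i+\psi\Big)&\le
	\sum_ic_i^2\,\E U_i+\tfrac12\E\|\nabla\psi\|^2,\\
\label{eq:var2}
	\Var\Big(\sum_ic_iU_i+\beta U\Big)&\le
	\sum_ic_i^2\,\E U_i+\beta^2\,\Xi .
\end{align}
\end{thm}

For $\psi=0$, inequality \eqref{eq:var1} is the variance bound of
\cite{OAI26}. For $c=0$ it is the even Poincar\'e inequality of
\cite{CFM04}. The point is that the two bounds may simply be added, with no
cross term.

\subsection{The remainder}

Let $D_j=\tau_{jl}\partial_l$ denote differentiation with respect to $z_j$.
These operators commute, and the adjoint of $D_j$ is $D_j^*=x_j-D_j$. We
have
\begin{equation}
\label{eq:comm}
	[D_l,D_j^*]=\tau_{lj},\qquad
	[\partial_l,\partial_j^*]=\partial_l\partial_jV .
\end{equation}
Fix an even $u\in C_c^\infty$, and define the compactly supported fields
$$
	P:=\tau\nabla^2u,\qquad T:=P\tau,\qquad
	W_i:=D_j^*P_{ij}=\partial_j^*T_{ij},\qquad Q:=\nabla W-P,
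$$
where $(\nabla W)_{ij}=\partial_jW_i$. The function in \eqref{eq:tests} is
$f=\partial_i^*W_i$.

\begin{lem}
\label{lem:rem}
The matrix $Q\tau$ is symmetric and has mean zero. Moreover,
$$
	\E f^2\ge\E\big[\tr Q^2+2\|W\|^2+\langle W,\nabla^2U\,W\rangle+
	\tr(\nabla^2U\,P\tau P^\top)\big].
$$
\end{lem}

\begin{proof}
Let $Y_{lij}:=D_lP_{ij}=D_lD_i\partial_ju$, which is symmetric in $l,i$.
By \eqref{eq:comm},
\begin{equation}
\label{eq:qtau}
	(Q\tau)_{il}=D_lW_i-T_{il}=D_j^*Y_{lij}.
\end{equation}
This proves the first claim. Integration by parts now gives
\begin{align}
\label{eq:i1}
	\E f^2&=\E\big[\tr((\nabla W)^2)+\langle W,\nabla^2V\,W\rangle\big],\\
\label{eq:i2}
	\E\tr(\nabla W\,P)&=\E[(\partial_i^*T_{ij})(\partial_l^*P_{lj})]
	=\E\big[\partial_lT_{ij}\,\partial_iP_{lj}
	+\tr(\nabla^2V\,P\tau P^\top)\big],\\
\label{eq:i3}
	\E\tr(QP)&=\E[(Q\tau)_{il}\,\partial_i\partial_lu]
	=\E[Y_{lij}\,D_j\partial_i\partial_lu],\\
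\label{eq:i4}
	\E\|W\|^2&=\E[(D_lW_i)P_{il}]
	=\E\big[Y_{ilj}Y_{ijl}+\tr(P\tau P^\top)\big].
\end{align}
The first two identities use \eqref{eq:comm}, and the last two use
\eqref{eq:qtau}.

To compare these expressions at a given point, choose an orthonormal basis
in which $\tau=\mathrm{diag}(t_1,\ldots,t_n)$ at that point. Define, with
no summation,
$$
	\hat Y_{lij}:=\sqrt{\frac{t_j}{t_lt_i}}\,Y_{lij},\qquad
	\hat u_{lij}:=\sqrt{t_lt_it_j}\,\partial_l\partial_i\partial_ju,\qquad
	R_{lij}:=\frac{\hat Y_{lij}+\hat Y_{lji}}2 .
$$
As $\partial_lT=(\partial_lP)\tau+\tau(\partial_lP)^\top-
\tau(\partial_l\nabla^2u)\tau$, we have, again with no summation,
$$
	\partial_lT_{ij}=\sqrt{\frac{t_it_j}{t_l}}\,(2R_{lij}-\hat u_{lij}),
	\qquad
	\partial_iP_{lj}=\sqrt{\frac{t_l}{t_it_j}}\,\hat Y_{lij}.
$$
Summing over all indices, we obtain
\begin{gather*}
	\partial_lT_{ij}\,\partial_iP_{lj}
	=2\|R\|^2-\langle\hat Y,\hat u\rangle,\qquad
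	Y_{lij}\,D_j\partial_i\partial_lu=\langle\hat Y,\hat u\rangle,\\
	Y_{ilj}Y_{ijl}=\sum_{i,j,l}t_i\hat Y_{ilj}\hat Y_{ijl}
	\le\sum_{i,j,l}t_iR_{ilj}^2\le\|R\|^2,
\end{gather*}
where the last step is \eqref{eq:tau}. Since
$\tr((\nabla W)^2)=\tr Q^2+\tr(QP)+\tr(\nabla W\,P)$, the identities
\eqref{eq:i1}--\eqref{eq:i3} combine to
$$
	\E f^2=\E\big[\tr Q^2+2\|R\|^2+\langle W,\nabla^2V\,W\rangle+
	\tr(\nabla^2V\,P\tau P^\top)\big].
$$
Finally, $\nabla^2V=I+\nabla^2U$, and \eqref{eq:i4} shows that
$\E[\|R\|^2+\tr(P\tau P^\top)]\ge\E\|W\|^2$.
\end{proof}

\subsection{End of proof}

Put $e_i:=\E U_i$ and
$d_i:=\E[fU_i]=\E\langle W,\nabla U_i\rangle=\E\tr(T\nabla^2U_i)$. As
$\tau$ is bounded, we may integrate by parts to get
$\E\tr(\tau\nabla^2U_i)=\E\langle x,\nabla U_i\rangle=qe_i$. Note also that
$P\tau P^\top=T\tau^{-1}T$. Following \cite{OAI26}, we apply
Cauchy-Schwarz to each of the two expressions for $d_i$:
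$$
	\E\langle W,\nabla^2U_i\,W\rangle\ge\frac{q-1}q\,\frac{d_i^2}{e_i},
	\qquad
	\E\tr(\nabla^2U_i\,T\tau^{-1}T)\ge\frac1q\,\frac{d_i^2}{e_i}.
$$
Lemma \ref{lem:rem} therefore yields
\begin{equation}
\label{eq:dual}
	2\,\E\Big[f\sum_ic_iU_i\Big]-\E f^2\le
	\sum_ic_i^2e_i-2\,\E\|W\|^2-\E\|\hat Q\|_{\rm HS}^2,
\end{equation}
where $\hat Q:=\tau^{-1/2}Q\tau^{1/2}$ is symmetric because $Q\tau$ is.

By Lemma \ref{lem:moment}, every even $F\in L^2(\mu)$ satisfies
$\Var F=\sup\{2\E[fF]-\E f^2\}$, the supremum being over the functions
\eqref{eq:tests}. Thus \eqref{eq:var1} follows from \eqref{eq:dual} and
$$
	2\,\E[f\psi]=2\,\E\langle W,\nabla\psi\rangle
	\le2\,\E\|W\|^2+\tfrac12\E\|\nabla\psi\|^2 .
$$

For \eqref{eq:var2}, note that $\nabla z=\tau^{-1}$, so that
$\E\langle z,W\rangle=\E\tr(T\tau^{-1})=\E\tr P$. Using
$\nabla U=\nabla V-x$ and $\E[Q\tau]=0$, we find
$$
	\E[fU]=\E\tr\nabla W-\E\langle x,W\rangle
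	=\E\tr(\hat Q(I-\tau))+\E\langle z-x,W\rangle .
$$
Hence $2\beta\,\E[fU]\le\E\|\hat Q\|_{\rm HS}^2+2\E\|W\|^2+\beta^2\Xi$,
which completes the proof of Theorem \ref{thm:var}.

\section{The logarithmic Ehrhard inequality}
\label{sec:main}

\subsection{Setting and main result}

Fix $k>0$. Let $X\sim\gamma_n$, and let $\rho$ be an independent positive
random variable with density $\chi(r)$ proportional to $r^{k-1}e^{-r^2/2}$.
The law of $X/\rho$ is $\pi_k$. Define the increasing bijection
$G_k:(0,1)\to\R$ by
$$
	G_k\big(\pi_k(\{|x_1|\le w\})\big)=\log w,
$$
and set $G_k(1)=+\infty$. This function does not depend on $n$. For
example,
$$
	G_1(a)=\log\tan\frac{\pi a}2,\qquad
	G_2(a)=\log\frac a{\sqrt{1-a^2}} .
$$

\begin{thm}
\label{thm:main}
Let $0<k\le2$ and $n\ge1$. For all symmetric convex sets
$K,L\subseteq\R^n$ and $0<\lambda<1$,
$$
	(1-\lambda)\,G_k(\pi_k(K))+\lambda\,G_k(\pi_k(L))
	\le G_k(\pi_k([K,L]_\lambda)).
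$$
Equality holds when $K$ and $L$ are parallel slabs.
\end{thm}

The case of slabs shows that any increasing function that satisfies the
same inequality is a concave function of $G_k$. In this sense, the theorem
cannot be improved.

The spherical statement in the introduction is the case $k=1$. Indeed,
central projection from the hemisphere around $o$ maps $2\sigma$ to
$\pi_1$, and maps the lune of half-angle $r$ to the slab with $w=\tan r$.
For $k=2$ we have $\pi_2(K)=\E e^{-\|X\|_K^2/2}$, where $\|\cdot\|_K$ is
the gauge of $K$. This case is thus a sharp inequality for Gaussian norms.

\begin{cor}
The quantity $Z(K):=\big(\int e^{-\|x\|_K^2/2}d\gamma_n\big)^{-2}-1$
satisfies
$$
	Z([K,L]_\lambda)\le Z(K)^{1-\lambda}Z(L)^\lambda,
$$
with equality for parallel slabs.
\end{cor}

\begin{rem}
For bounded $K$, the quantity $\exp G_k(\pi_k(\varepsilon K))$ is
asymptotic to a constant times $\varepsilon^n\mathrm{vol}(K)$ as
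$\varepsilon\downarrow0$. Theorem \ref{thm:main} therefore contains the
logarithmic Brunn-Minkowski inequality. Applied to dilates, it gives the
optimal form of the B-inequality for $\pi_k$: the function
$t\mapsto G_k(\pi_k(e^tK))$ is concave.
\end{rem}

We now turn to the proof. By passing to cylinders, we may assume $n\ge2$.
To a symmetric convex set $K\ne\R^n$ with gauge $N$ we associate the
function
$$
	\psi(x,\rho):=\rho^2-N(x)^2,\qquad
	\tfrac12\|\nabla\psi\|^2=2\rho^2+2N^2\|\nabla N\|^2,
$$
where $\nabla\psi$ is the gradient in $(x,\rho)$. Evaluating at $(X,\rho)$,
we have $\pi_k(K)=\PP[\psi>0]$. The proof compares the two quantities
$$
	A(K):=\E\psi_+,\qquad
	B(K):=\E\big[(\tfrac12\|\nabla\psi\|^2-\psi^2)\mathbf1_{\psi>0}\big].
$$

\subsection{Adding the radial variable}

We first extend \eqref{eq:var1} to the pair $(X,\rho)$. The argument is an
infinitesimal form of Pr\'ekopa's theorem; similar arguments are used in
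\cite{Sar16,Kol26}.

\begin{lem}
\label{lem:radial}
Let $U_i:=(\langle p_i,X\rangle/\rho)^q$ and $U:=\sum_iU_i$. Under the
probability measure $\tilde\PP$ proportional to $e^{-U}\PP$, we have for
all $c\in\R^m$ and $\beta\in\R$
$$
	\widetilde{\Var}\Big(\sum_ic_iU_i+\beta\psi\Big)\le
	\sum_ic_i^2\,\tilde\E U_i+\frac{\beta^2}2\tilde\E\|\nabla\psi\|^2 .
$$
\end{lem}

\begin{proof}
Let $F:=\sum_ic_iU_i+\beta\psi$, and let a subscript $s$ denote
conditioning on $\log\rho=s$ under $\tilde\PP$. By \eqref{eq:var1}, the
quadratic form in $\xi=(c,\beta)$ given by
$$
	\mathcal Q_s(\xi,\xi):=\sum_ic_i^2\,\E_sU_i
	+\frac{\beta^2}2\E_s\|\nabla_x\psi\|^2-\Var_sF
$$
is nonnegative. Write $e^{-\Theta(s)}$ for the density of $\log\rho$ under
$\tilde\PP$. Let $\bar F(s):=\E_sF$ and $\eta:=((q,\ldots,q),0)$. As
$\partial_sU_i=-qU_i$, differentiation gives
$$
	\Theta''=2\rho^2+\mathcal Q_s(\eta,\eta),\qquad
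	\bar F'=2\beta\rho^2-\mathcal Q_s(\xi,\eta).
$$
Thus $(\bar F')^2\le(2\beta^2\rho^2+\mathcal Q_s(\xi,\xi))\,\Theta''$ by
Cauchy-Schwarz. The Brascamp-Lieb inequality \cite{BL76} yields
$$
	\widetilde{\Var}\,\bar F\le\tilde\E\big[(\bar F')^2/\Theta''\big]
	\le\tilde\E\big[\tfrac12\beta^2(\partial_\rho\psi)^2
	+\mathcal Q_s(\xi,\xi)\big].
$$
Adding $\tilde\E\Var_sF$ to both sides concludes the proof.
\end{proof}

\subsection{Comparison with slabs}

For $0<a<1$, define $\kappa(a):=B(S)/A(S)^2$, where $S$ is a slab with
$\pi_k(S)=a$.

\begin{lem}
\label{lem:slab}
The function $\kappa$ is continuous, $\kappa\ge-1$, and
$$
	\frac{\kappa(a)}{1+a\kappa(a)}=-\frac{G_k''(a)}{G_k'(a)} .
$$
\end{lem}

\begin{proof}
Let $S=\{|x_1|\le w\}$ with $w=e^t$, and let $a(t)=\PP[|X_1|\le e^t\rho]$.
Absorbing $e^t$ into the density of $\rho$ or of $X_1$ and differentiating
shows that
$\dot a=\E[(\rho^2-k)\mathbf1_{\psi>0}]=\E[(1-X_1^2)\mathbf1_{\psi>0}]$.
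Therefore
$$
	A(S)=(1+w^{-2})\,\dot a-(w^{-2}-k)\,a .
$$
The operator $\mathscr L=\Delta_x-\langle x,\nabla_x\rangle
+\partial_\rho^2+(\frac{k-1}\rho-\rho)\partial_\rho$ satisfies
$\mathscr L\psi=2k-2w^{-2}-2\psi$, and
$\E[\|\nabla\psi\|^2\mathbf1_{\psi>0}]=-\E[\psi_+\mathscr L\psi]$. Hence
$B(S)=(w^{-2}-k)A(S)$, that is,
$$
	\kappa(a)=\frac{w^{-2}-k}{A(S)}=-\frac{\E\psi}{\E\psi_+}\ge-1 .
$$
Finally, $\dot a$ is proportional to $w(1+w^2)^{-(k+1)/2}$, so
$$
	\frac{\kappa}{1+a\kappa}=\frac{1-kw^2}{(1+w^2)\,\dot a}
	=\frac{\ddot a}{\dot a^2}.
$$
This equals $-G_k''/G_k'$ because $G_k(a(t))=t$.
\end{proof}

The next result is the only place where we use $k\le2$. It relies on the
S-inequality \cite{LO99}: if a symmetric convex set $K$ and a slab $S$ have
the same Gaussian measure, then $\gamma_n(rK)\ge\gamma_n(rS)$ for $r\ge1$,
and $\gamma_n(rK)\le\gamma_n(rS)$ for $0<r\le1$.

\begin{prop}
\label{prop:comp}
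If $0<k\le2$, then $B(K)\le\kappa(\pi_k(K))\,A(K)^2$ for every symmetric
convex set $K\ne\R^n$.
\end{prop}

\begin{proof}
Define for $r\ge0$
$$
	a_0(r):=\PP[\rho>r],\qquad a_1(r):=\E(\rho^2-r^2)_+,\qquad
	J(r):=\int_0^rv^2a_0(v)\,dv .
$$
As $N$ is convex, $\Delta N\ge0$ in the sense of distributions. We test
this against $J(N)e^{-\|x\|^2/2}$ and use $\langle x,\nabla N\rangle=N$ to
obtain
$$
	\E[N^2a_0(N)\|\nabla N\|^2]\le\E[NJ(N)].
$$
Equality holds for a slab, as $\Delta N$ is then supported on $\{N=0\}$.
It follows that $A(K)=\E a_1(N)$ and $B(K)\le\E b(N)$, with equality for
slabs, where
$$
	b(r):=2\,\E[\rho^2\mathbf1_{\rho>r}]-\E(\rho^2-r^2)_+^2+2rJ(r).
$$

Let $S$ be a slab with $\pi_k(S)=\pi_k(K)=:a$, and let $N_S$ be its gauge.
Put $\ell:=-\kappa(a)(A(K)+A(S))$ and $\phi:=b+\ell a_1$. As
$B(S)=\kappa(a)A(S)^2$, we have
\begin{align*}
	B(K)-\kappa(a)A(K)^2&=B(K)-B(S)+\ell\,(A(K)-A(S))\\
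	&\le\E\phi(N)-\E\phi(N_S).
\end{align*}
Note that $\ell\le2k$, since $\kappa\ge-1$ and $0<A\le\E\rho^2=k$.

We claim that $\phi'/\chi$ is nondecreasing. Using
$a_1=(k-r^2)a_0+r\chi$, we compute
$$
	a_1'=-2ra_0,\qquad
	b'=-2r^2\chi+4ra_1+2r^3a_0+2J=2r^2\chi+(4kr-2r^3)a_0+2J .
$$
In terms of the function
$$
	M(r):=\frac{ra_0(r)}{\chi(r)}
	=\int_0^\infty\Big(1+\frac{2v}{r^2}\Big)^{k/2-1}e^{-v}\,dv,
$$
this becomes
$$
	\frac{\phi'(r)}{2\chi(r)}=r^2(1-M(r))+(2k-\ell)M(r)
	+r^2\int_0^1v^ke^{r^2(1-v^2)/2}M(rv)\,dv .
$$
As $k\le2$, the function $M$ is nondecreasing, and hence so are the last
two terms. The function $y\mapsto1-(1+y)^{k/2-1}$ is concave and vanishes
at zero, so its ratio to $y$ is nonincreasing. Taking $y=2v/r^2$ shows that
the first term is nondecreasing as well. This proves the claim.

Now let $\Gamma(r):=\gamma_n(rK)-\gamma_n(rS)$. Since
$\int_0^\infty\Gamma\chi\,dr=\pi_k(K)-\pi_k(S)=0$, the continuous function
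$\Gamma$ vanishes at some $r_0>0$. By the S-inequality, $\Gamma\le0$ on
$(0,r_0)$ and $\Gamma\ge0$ on $(r_0,\infty)$. Therefore
$$
	\E\phi(N)-\E\phi(N_S)=-\int_0^\infty\phi'\,\Gamma\,dr
	=-\int_0^\infty\Big(\frac{\phi'}\chi-\frac{\phi'(r_0)}{\chi(r_0)}\Big)
	\Gamma\chi\,dr\le0 . \qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: polyhedra}

Fix nonzero $p_1,\ldots,p_m\in\R^n$ and $\alpha_1,\ldots,\alpha_m\in\R$.
For $t\in[0,1]$, let
\begin{equation}
\label{eq:poly}
	p_i(t):=e^{-\alpha_it}p_i,\qquad
	K_t:=\{x:|\langle p_i(t),x\rangle|\le1\mbox{ for all }i\}.
\end{equation}
We show that $G_k(a(t))$ is concave, where $a(t):=\pi_k(K_t)$.

Let $N,\psi,A,B$ be associated to $K_t$, and define $U_i,U$ as in Lemma
\ref{lem:radial} using the vectors $p_i(t)$. Set $c_i:=-q\alpha_i$,
$g:=\sum_ic_iU_i$, and
$$
	a_q:=\E e^{-U},\qquad A_q:=\E[\psi e^{-U}],\qquad
	B_q:=\E[(\tfrac12\|\nabla\psi\|^2-\psi^2)e^{-U}].
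$$
Then $\dot a_q=-\E[ge^{-U}]$ and
$\ddot a_q=\E[(g^2-\sum_ic_i^2U_i)e^{-U}]$. Expanding the variance in Lemma
\ref{lem:radial} and multiplying by $a_q$, we get for every $\beta\in\R$
\begin{equation}
\label{eq:ode}
	\ddot a_q\le\frac{(\beta A_q-\dot a_q)^2}{a_q}+\beta^2B_q
	-2\beta\,\E[g\psi e^{-U}].
\end{equation}

We now let $q\to\infty$. The ratio $v:=N/\rho$ satisfies
$v^q\le U\le mv^q$ and $\psi=\rho^2(1-v^2)$. Given $X$, the law of $v$ is
$\rho\chi(\rho)\,dv/v$, and both $\rho\chi(\rho)$ and $\rho^3\chi(\rho)$
are bounded. Hence there is a constant $C$, independent of $q$ and $t$,
such that
\begin{align*}
	|\dot a_q|&\le C\int_0^\infty qv^qe^{-v^q}\frac{dv}v=C,\\
	\E|g\psi e^{-U}|&\le
	C\int_0^\infty qv^qe^{-v^q}|1-v^2|\frac{dv}v\to0,\\
	\E|e^{-U}-\mathbf1_{\psi>0}|&\le
	C\int_0^1v^q\frac{dv}v+C\int_1^\infty e^{-v^q}\frac{dv}v\to0 .
\end{align*}
By the last estimate and Cauchy-Schwarz, $(a_q,A_q,B_q)\to(a,A,B)$
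uniformly in $t$. Moreover, $B$ is bounded, and $a$, $1-a$, and $A$ are
bounded away from zero on $[0,1]$.

Choose $\beta=\vartheta\dot a_q/A$ in \eqref{eq:ode}, where
$\vartheta:=1/(1+a\kappa(a))$. Proposition \ref{prop:comp} and Lemma
\ref{lem:slab} give, uniformly in $t$,
\begin{align*}
	\ddot a_q&\le
	\Big(\frac{(1-\vartheta)^2}a+\vartheta^2\kappa(a)\Big)\dot a_q^2+o(1)\\
	&=\frac{\kappa(a)}{1+a\kappa(a)}\,\dot a_q^2+o(1)
	=-\frac{G_k''(a_q)}{G_k'(a_q)}\,\dot a_q^2+o(1).
\end{align*}
Thus $(G_k\circ a_q)''\le o(1)$ uniformly on $[0,1]$, and the limit
$G_k\circ a$ is concave.

\subsection{Proof of Theorem \ref{thm:main}: general case}
\label{sec:approx}

Only directions in which both $h_K$ and $h_L$ are finite contribute to the
definition of $[K,L]_\lambda$. If there are none, then
$[K,L]_\lambda=\R^n$ and the inequality is trivial. Otherwise, by the
Lindel\"of property, a sequence $\theta_1,\theta_2,\ldots$ of such
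directions already defines $[K,L]_\lambda$. The sets
$$
	K_t^m:=\{x:|\langle x,\theta_i\rangle|\le
	h_K(\theta_i)^{1-t}h_L(\theta_i)^t\mbox{ for }i\le m\}
$$
have the form \eqref{eq:poly}, with $K_0^m\supseteq K$ and
$K_1^m\supseteq L$. As $G_k$ is increasing,
$$
	(1-\lambda)\,G_k(\pi_k(K))+\lambda\,G_k(\pi_k(L))
	\le G_k(\pi_k(K_\lambda^m)).
$$
Since $K_\lambda^m\downarrow[K,L]_\lambda$, the inequality follows as
$m\to\infty$. Equality for parallel slabs holds by the definition of $G_k$.

\section{The Gaussian measure}
\label{sec:gauss}

\subsection{Concavity of optimal order}

The Gaussian counterpart of $G_k$ is
$G(a):=\log\Phi^{-1}(\frac{1+a}2)$. We interpolate between the logarithm
and $G$ by setting
$$
	G^{(\delta)}(a):=\int_{1/2}^a\big(vG'(v)\big)^\delta\,\frac{dv}v,
	\qquad 0<a\le1 .
$$
Up to additive constants, $G^{(0)}=\log$ and $G^{(1)}=G$.

To see the meaning of $\delta$, consider a smooth path $a=e^{-y(t)}$ in
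$(0,1)$. The function $G^{(\delta)}(a)$ is concave in $t$ if and only if
\begin{equation}
\label{eq:local}
	\ddot y\ge\delta\,\omega(a)\,\dot y^2,\qquad
	\omega(a):=1+\frac{aG''(a)}{G'(a)}=1+\frac{a(w^2-1)}{2w\Phi'(w)},
\end{equation}
where $a=2\Phi(w)-1$. The case $\delta=0$ corresponds to \eqref{eq:logbm}.
Parallel slabs give equality in \eqref{eq:local} with $\delta=1$, so no
$\delta>1$ is possible.

\begin{thm}
\label{thm:gauss}
There is a universal constant $\delta>0$ such that for all $n\ge1$, all
symmetric convex sets $K,L\subseteq\R^n$, and $0<\lambda<1$,
$$
	(1-\lambda)\,G^{(\delta)}(\gamma_n(K))
	+\lambda\,G^{(\delta)}(\gamma_n(L))
	\le G^{(\delta)}(\gamma_n([K,L]_\lambda)).
$$
\end{thm}

The proof uses two recent theorems that were not needed for Theorem
\ref{thm:main}. There are universal constants $C_1,C_2$ such that every
log-concave probability density $\varrho$ on $\R^d$ with covariance matrix
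$\Sigma$ satisfies
\begin{equation}
\label{eq:kls}
	\Var_\varrho F\le C_1\int\langle\nabla F,\Sigma\nabla F\rangle\varrho,
	\qquad
	\|\varrho\|_\infty^2\det\Sigma\le C_2^d,
\end{equation}
the first for all Lipschitz $F$. The first inequality is the
Kannan-Lov\'asz-Simonovits conjecture, proved in the preprints
\cite{SZ26,BKL26,BK26}. The second is the slicing theorem \cite{KL25}.

\subsection{An entropy bound}

We return to the setting of section \ref{sec:var}. Let $H$ be the relative
entropy of $\mu$ with respect to $\gamma_n$.

\begin{lem}
\label{lem:xi}
We have $\Xi\le C(e^{2H}-1)$ for a universal constant $C\ge1$.
\end{lem}

\begin{proof}
Write $\mathsf h$ for differential entropy, and let
$\mathsf h_0:=\frac12\log(2\pi e)$. Integration by parts gives
$\E\tau=\E[xx^\top]$ and $\E\langle x,z\rangle=n$. Set $\Omega:=I-\E\tau$,
so that $0\le\Omega\le I$ and
$\mathsf h(\mu)=n\mathsf h_0-H-\frac12\tr\Omega$.

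We begin with an argument from \cite{CFG16}. The functional Santal\'o
inequality \cite{Bal86} states that
$\int e^{-\varphi}\int e^{-\varphi^*}\le(2\pi)^n$ for even $\varphi$, where
$\varphi^*$ is the Legendre transform. We have
$\mathsf h(\nu)=\E\varphi(z)$ and
$\mathsf h(\mu)\le\E\varphi^*(x)+\log\int e^{-\varphi^*}$. As
$\varphi(z)+\varphi^*(x)=\langle x,z\rangle$, it follows that
\begin{equation}
\label{eq:sant}
	\mathsf h(\nu)\le2n\mathsf h_0-\mathsf h(\mu)
	=n\mathsf h_0+H+\tfrac12\tr\Omega .
\end{equation}
The change of variables formula now gives
$-\E\log\det\tau=\mathsf h(\nu)-\mathsf h(\mu)\le2H+\tr\Omega$. Since
$t-1-\log t\ge\frac12(1-t)^2$ on $(0,1]$, we conclude that
\begin{equation}
\label{eq:stein}
	\E\|I-\tau\|_{\rm HS}^2\le4H\le2(e^{2H}-1).
\end{equation}

Next, let $\Sigma$ be the covariance matrix of $\nu$, and set
$C_3:=4\pi e^2C_2$. Let $s_1,\ldots,s_d$ be the eigenvalues of $\Sigma$
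that exceed $C_3$, and let $E$ be the span of their eigenvectors. We claim
that
\begin{equation}
\label{eq:top}
	s_1+\cdots+s_d\le C_3(e^{2H}-1).
\end{equation}
We may assume $d\ge1$. Write $z=(z',z'')\in E\oplus E^\perp$. The
logarithmic Sobolev inequality says that a density on $\R^j$ with Fisher
information $\mathcal I$ has entropy at least
$j\mathsf h_0+\frac12(j-\mathcal I)$. The conditional law of $z''$ given
$z'$ has mean Fisher information
$\E\|\nabla_{z''}\varphi\|^2=\tr_{E^\perp}\E[xx^\top]$. Therefore
$\mathsf h(z''|z')\ge(n-d)\mathsf h_0+\frac12\tr_{E^\perp}\Omega$, and
\eqref{eq:sant} yields
$$
	\mathsf h(z')\le d\,\mathsf h_0+H+d/2 .
$$
On the other hand, $z'$ is log-concave, so \eqref{eq:kls} gives
$e^{2\mathsf h(z')}\ge C_2^{-d}s_1\cdots s_d$. Hence
$\prod_i(2s_i/C_3)\le e^{2H}$. Every factor exceeds $2$, so the sum of the
factors is at most their product, and $e^{2H}\le2(e^{2H}-1)$. This proves
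\eqref{eq:top}.

Finally, $z-x$ is an odd function of $z$ with Jacobian $I-\tau$. Applying
\eqref{eq:kls} under $\nu$ to each of its coordinates, and using
\eqref{eq:tau}, we obtain
$$
	\E\|z-x\|^2\le C_1\E\tr(\Sigma(I-\tau)^2)
	\le C_1\big(s_1+\cdots+s_d+C_3\E\|I-\tau\|_{\rm HS}^2\big).
$$
The lemma follows from \eqref{eq:stein} and \eqref{eq:top}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}

We may again assume $n\ge2$. With the vectors of \eqref{eq:poly}, let
$U_i:=\langle p_i(t),x\rangle^q$, $c_i:=-q\alpha_i$, and
$y(t):=-\log\int e^{-U}d\gamma_n$. Taking expectations under the
corresponding measure $\mu$, we have
$$
	y=H+\E U,\qquad \dot y=\sum_ic_i\E U_i,\qquad
	\ddot y=\sum_ic_i^2\E U_i-\Var\Big(\sum_ic_iU_i\Big).
$$
Inequality \eqref{eq:var2}, with $c_i-\beta$ in place of $c_i$, gives
$\ddot y\ge2\beta\dot y-\beta^2(\E U+\Xi)$. By Lemma \ref{lem:xi},
$\E U+\Xi\le C(e^{2y}-1)$. Optimizing over $\beta$, we find
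$$
	\ddot y\ge\frac{\dot y^2}{C(a^{-2}-1)},\qquad a=e^{-y}.
$$

The continuous function $\omega(a)(a^{-2}-1)$ tends to $\pi/3$ as
$a\downarrow0$ and to $2$ as $a\uparrow1$, so it is bounded. Thus
\eqref{eq:local} holds with a universal $\delta>0$, and
$G^{(\delta)}(\int e^{-U}d\gamma_n)$ is concave in $t$. As $q\to\infty$,
the integral converges to $\gamma_n(K_t)$ by dominated convergence, so
$G^{(\delta)}(\gamma_n(K_t))$ is concave. The approximation of section
\ref{sec:approx} completes the proof.

\begin{rem}
We conjecture that Theorem \ref{thm:main} holds for all $k>0$, and hence
that Theorem \ref{thm:gauss} holds with $\delta=1$. Our proof does not give
this: the function $M$ in Proposition \ref{prop:comp} is decreasing when
$k>2$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BK26}
K.~Balasubramanian and S.~Kasiviswanathan, A dimension-free bound on the
Poincar\'e constant of isotropic log-concave measures, arXiv:2610.07728.

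\bibitem{Bal86}
K.~Ball, \emph{Isometric problems in $\ell_p$ and sections of convex sets},
Ph.D. thesis, Cambridge, 1986.

\bibitem{BKL26}
P.~Bizeul, B.~Klartag, and J.~Lehec, Presenting a proof of the
Kannan-Lov\'asz-Simonovits conjecture, arXiv:2610.05474.

\bibitem{Bor03}
C.~Borell, The Ehrhard inequality, \emph{C. R. Math. Acad. Sci. Paris} 337
(2003), 663--666.

\bibitem{BLYZ12}
K.~J. B\"or\"oczky, E.~Lutwak, D.~Yang, and G.~Zhang, The
log-Brunn-Minkowski inequality, \emph{Adv. Math.} 231 (2012), 1974--1997.

\bibitem{BL76}
H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn-Minkowski and
Pr\'ekopa-Leindler theorems, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{BMZ26}
T.~Byczkowski, J.~Ma{\l}ecki, and T.~\.Zak, Ehrhard-type inequalities for
radial measures, arXiv:2611.27935.

\bibitem{Caf00}
L.~A. Caffarelli, Monotonicity properties of optimal transportation and the
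FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000),
547--563.

\bibitem{CFG16}
U.~Caglar, M.~Fradelizi, O.~Gu\'edon, J.~Lehec, C.~Sch\"utt, and E.~M.
Werner, Functional versions of $L_p$-affine surface area and entropy
inequalities, arXiv:1402.3250.

\bibitem{CP23}
S.~Chewi and A.-A. Pooladian, An entropic generalization of Caffarelli's
contraction theorem via covariance inequalities, \emph{C. R. Math. Acad.
Sci. Paris} 361 (2023).

\bibitem{CFM04}
D.~Cordero-Erausquin, M.~Fradelizi, and B.~Maurey, The (B) conjecture for
the Gaussian measure of dilates of symmetric convex sets and related
problems, \emph{J. Funct. Anal.} 214 (2004), 410--427.

\bibitem{CK15}
D.~Cordero-Erausquin and B.~Klartag, Moment measures, \emph{J. Funct.
Anal.} 268 (2015), 3834--3866.

\bibitem{Ehr83}
A.~Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53
(1983), 281--301.

\bibitem{EM21}
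A.~Eskenazis and G.~Moschidis, The dimensional Brunn-Minkowski inequality
in Gauss space, \emph{J. Funct. Anal.} 280 (2021).

\bibitem{Fat19}
M.~Fathi, Stein kernels and moment maps, \emph{Ann. Probab.} 47 (2019),
2172--2185.

\bibitem{HTW26}
Y.~Huang, S.~Tang, and S.~Wang, From Cauchy to Gaussian: sharp lower
deviations and Ehrhard-type inequality, arXiv:2610.14880.

\bibitem{KL25}
B.~Klartag and J.~Lehec, Affirmative resolution of Bourgain's slicing
problem using Guan's bound, \emph{Geom. Funct. Anal.} 35 (2025).

\bibitem{Kol26}
A.~V. Kolesnikov, A logarithmic Brascamp-Lieb variance inequality,
arXiv:2610.21669.

\bibitem{LO99}
R.~Lata{\l}a and K.~Oleszkiewicz, Gaussian measures of dilatations of
convex symmetric sets, \emph{Ann. Probab.} 27 (1999), 1922--1938.

\bibitem{Liv24}
G.~V. Livshyts, On a conjectural symmetric version of Ehrhard's inequality,
\emph{Trans. Amer. Math. Soc.} 377 (2024).

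\bibitem{OAI26}
OpenAI, The logarithmic Brunn-Minkowski conjecture, preprint, September 23,
2026, \texttt{github.com/openai/math}.

\bibitem{Sar16}
C.~Saroglou, More on logarithmic sums of convex bodies,
\emph{Mathematika} 62 (2016), 818--841.

\bibitem{SZ26}
Song and Zhang, An $O(1)$ bound for the KLS constant, preprint, 2026.

\bibitem{vH18}
R.~van Handel, The Borell-Ehrhard game, \emph{Probab. Theory Related
Fields} 170 (2018), 555--585.

\end{thebibliography}

\end{document}
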